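\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{cor}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem*{maintheorem}{Main Theorems}
\newtheorem*{mainproblem}{Main Problems}
\numberwithin{definition}{section}
\numberwithin{equation}{section}

\def\D{{\mathbb{D}}}
\def\C{{\mathbb{C}}}
\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\def\BB{{\mathcal{B}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Completely invariant Fatou components]{Completely invariant Fatou components of entire functions of finite order or of bounded type}
\author{Claude}
\date{Autonomous unpublished manuscript}

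\begin{abstract}
A Fatou component $U$ of an entire function $f$ is completely invariant if $f^{-1}(U)=U$. Baker stated in 1970 that a transcendental entire function has at most one such component. His proof is flawed, and the topological statement behind it is false, both for functions of finite order and in the Eremenko--Lyubich class $\BB$. We prove Baker's assertion for all functions of finite order, and for all functions that are bounded on an unbounded connected set. The latter include the class $\BB$ and the functions with a finite asymptotic value. As an application, the Fatou set of any of these functions is empty, is connected, or has infinitely many components. We also show that if a function in $\BB$ has a completely invariant Fatou component, then all its other periodic Fatou components are Siegel discs.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a transcendental entire function, with iterates $f^n$ and maximum modulus $M(r)=\max_{|z|=r}|f(z)|$. The Fatou set of $f$ is the largest open set on which the iterates form a normal family, and its complement is the Julia set $J(f)$. We shall study the following components of the Fatou set.

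\begin{definition}[Completely invariant components and basins]
A Fatou component $U$ of $f$ is completely invariant if $f^{-1}(U)=U$. It is a basin if, for some $m\geq1$, we have $f^m(U)\subset U$ and $(f^{mn})_n$ converges in $U$ to a finite constant.
\end{definition}

We refer to \cite{Bergweiler} for the following classical facts. All iterates of $f$ have the same Fatou set. A periodic Fatou component is simply connected, and it is a basin (attracting or parabolic), a Siegel disc or a Baker domain. A Baker domain contains a path tending to $\infty$. A completely invariant component is unbounded, by Picard's theorem, and its closure contains $J(f)$, by Montel's theorem.

In \cite{Baker1970}, Baker stated that $f$ has at most one completely invariant Fatou component. In 2016 Duval found a flaw in the proof, and Rempe-Gillen and Sixsmith \cite{RS} showed that it cannot be repaired by topology alone. Indeed, Baker's argument would imply that two disjoint simply connected domains never both have connected preimage under $f$. This fails for $z+e^z$. It also fails for a function with finite asymptotic values, and for a function in the class $\BB$ of functions \emph{of bounded type}, whose critical and finite asymptotic values form a bounded set. Two questions were thereby left open.

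\begin{mainproblem}
Let $f$ be a transcendental entire function.
\begin{enumerate}
\item Can $f$ have two completely invariant Fatou components?
\item If $f$ has one, which other periodic Fatou components can it have?
\end{enumerate}
\end{mainproblem}

Problem (1) is posed in \cite{Eremenko} and \cite{RS}. Problem (2) is part of a question of Baker, who asked whether a completely invariant component must be the whole Fatou set; see \cite[Section 4.9]{Bergweiler}. The answer to Problem (1) is known to be negative if $f$ has only finitely many singular values, or if $f$ omits a value; see \cite[Theorem 1.3 and Corollary 1.4]{RS} and \cite{BE}. The other criteria in \cite{RS} are conditions on the components themselves, such as the accessibility of $\infty$. A completion of Baker's argument was proposed in the preprint \cite{DS}, which we do not use.

We consider two conditions on $f$:
\begin{itemize}
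\item[(G)] $\log\log M(r)=O((\log r)^p)$ as $r\to\infty$, for some $p\in[1,2)$;
\item[(B)] $f$ is bounded on some unbounded connected set.
\end{itemize}
The case $p=1$ of (G) says that $f$ has finite order. Condition (B) places no restriction on the growth. It holds if $f$ has a finite asymptotic value, and it holds for every $f\in\BB$, since such a function is bounded on the boundary of a tract \cite{EL}. So each of the three counterexamples quoted above satisfies (G) or (B). Our results are as follows.

\begin{maintheorem}
Let $f$ be a transcendental entire function.
\begin{enumerate}
\item If $f$ satisfies {\rm(G)} or {\rm(B)}, then $f$ has at most one completely invariant Fatou component. The same is true of every iterate of $f$.
\item If $f$ satisfies {\rm(B)} and has a completely invariant basin $U$, then $f^m$ is injective on every Fatou component $V\neq U$ with $f^m(V)\subset V$.
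\end{enumerate}
\end{maintheorem}

This settles Problem (1) for functions of finite order and for the class $\BB$. We make no claim about Problem (1) for arbitrary entire functions.

One of our tools is the path lifting method of Charpentier, Manolaki and Maronikolakis \cite{CMM}. To prove that composition from the left preserves Abel universality, they perturb a polygonal path, one vertex at a time, until the Gross Star Theorem allows it to be lifted. This is a variant of a theorem of Iversen \cite{Iversen}. We run their construction for two inverse branches at once, and so reduce both theorems to finding a path from a second component $V$ to $\infty$ that avoids $\overline U$.

The main work is to show that $U$ cannot wind tightly around $V$. We bound the winding of a connected set $A\subset U$ in terms of that of $f(A)$, by confining $A$ behind a barrier. The barrier is built from lifts of circles and of rays, and the rays are selected by a quantitative form of the length--area argument of Gross. Since compact subsets of a basin shrink to points under iteration, a backward induction gives a bound on all of $U$. This is the step where the dynamics is essential.

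Here is the plan. Section \ref{lifting} deals with path lifting, and Section \ref{winding} with the winding estimates. In Section \ref{separation} we construct the path from $V$ to $\infty$. Section \ref{applications} contains the proof of the Main Theorems and two applications.

\section{Path lifting and connected preimages}\label{lifting}

The purpose of this section is to prove the following obstruction. It is a variant of \cite[Theorem 1.3(f)]{RS}, and the idea of joining two lifts of one path goes back to \cite{Baker1970}.

\begin{theorem}\label{obstruction}
Let $U$ be an unbounded domain with $f^{-1}(U)=U$, and let $V$ be a domain disjoint from $U$ with $f(V)\subset V$. If $f$ is not injective on $V$, then $V$ contains no path tending to $\infty$.
\end{theorem}

We need the Gross Star Theorem.

\begin{theorem}[Gross \cite{Gross}]\label{gross}
If $f'(w)\neq0$, then the local inverse of $f$ that maps $f(w)$ to $w$ can be continued analytically along almost every ray starting from $f(w)$.
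\end{theorem}

The next lemma is the construction of \cite[Theorem 2.3]{CMM}, carried out for two branches.

\begin{lemma}\label{polygon}
Let $w_1,w_2$ be non-critical points with $f(w_1)=f(w_2)=y_0$. Consider a polygonal path in an open set $G$, with finitely or infinitely many vertices $y_0,y_1,\dots$, and let $\varepsilon_j>0$. Then there is a polygonal path $Z$ in $G$, with vertices $y_0'=y_0$ and $y_j'\in D(y_j,\varepsilon_j)$, that has lifts $Z_1,Z_2$ under $f$ starting at $w_1,w_2$ and containing no critical point. If $w_1\neq w_2$, then $Z_1(t)\neq Z_2(t)$ for all $t$.
\end{lemma}

\begin{proof}
We decrease the $\varepsilon_j$ so that every choice of vertices gives a path in $G$. Suppose that both lifts have been defined up to $y_j'$. They end at non-critical points, so by Theorem \ref{gross} both can be continued along almost every ray from $y_j'$. One of these rays meets $D(y_{j+1},\varepsilon_{j+1})$, and we choose $y_{j+1}'$ in the intersection. The last assertion follows from the uniqueness of lifts away from critical points.
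\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
Since $f$ is open and not injective on $V$, there are distinct non-critical points $w_1,w_2\in V$ with the same image $y_0$. Suppose that $V$ contains a path tending to $\infty$. Then it contains a simple polygonal path from $y_0$ to $\infty$, and this path remains simple if its vertices are moved little enough. Lemma \ref{polygon} gives a simple polygonal path $Z\subset V$ from $y_0$ to $\infty$ with lifts $Z_1,Z_2$. These lifts are simple and disjoint, they tend to $\infty$, and they avoid $U$.

An arc from $w_1$ to $w_2$ in $V$ has a subarc $T$ that joins $Z_1$ to $Z_2$ and meets them only at its endpoints. Together with the tails of $Z_1$ and $Z_2$, it forms a simple curve $\Gamma$ that tends to $\infty$ in both directions and avoids $U$. Let $H$ be the component of $\C\setminus\Gamma$ that does not contain $U$.

Some homeomorphism of $\C$ maps $Z$ onto $[0,\infty)$. Hence there is a compact set $K\supset f(T)$ for which $G=\C\setminus(Z\cup K)$ is connected. The sets $U$ and $f(H)$ are open and unbounded, so both meet $G$. Choose a non-critical point $w\in H$ with $f(w)\in G$. By Lemma \ref{polygon}, some path in $G$ from $f(w)$ to $U$ has a lift starting at $w$. This lift stays in $H$, because $f(\Gamma)\cap G=\emptyset$. It ends in $f^{-1}(U)=U$, which is a contradiction.
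\end{proof}

The same lemma provides values with many preimages.

\begin{lemma}\label{many}
Let $V$ be a Fatou component with $f(V)\subset V$, on which $f$ is not injective. Then there is $b\in V$ such that, for every $k$, the equation $f^k(z)=b$ has at least $2^k$ distinct solutions in $V$.
\end{lemma}

\begin{proof}
The set $O_k$ of points of $V$ with at least $2^k$ preimages in $V$ under $f^k$ is open. By Baire's theorem it suffices to show that it is dense in $V$. This is clear for $k=0$; assume it for $k-1$, and let $D\subset V$ be a disc. We apply Lemma \ref{polygon} to two distinct non-critical points of $V$ with the same image, and to a path in $V$ ending in $D$. The lifts stay in the Fatou set, hence in $V$. So on some disc $D'\subset D$ there are inverse branches $g_1,g_2:D'\to V$ of $f$ with disjoint images. Then $g_1^{-1}(O_{k-1})\cap g_2^{-1}(O_{k-1})$ is a non-empty subset of $O_k\cap D$.
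\end{proof}

\section{Winding estimates}\label{winding}

No iteration takes place in this section. Besides $f$, we fix the following data:
\begin{itemize}
\item a smooth Jordan curve $C$, free of zeros of $f$, that surrounds the origin and at least $8$ zeros of $f$;
\item a simply connected domain $U$ outside $C$, on which $f$ has no zeros, and a point $a\in U$;
\item continuous branches $\alpha$ of $\frac1{2\pi}\arg z$ and $\omega$ of $\frac1{2\pi}\arg f(z)$ on $U$.
\end{itemize}

\begin{definition}
A set $A\subset U$ is admissible if it is path connected and contains $a$. A function $\Phi:(0,\infty)\to(0,\infty]$ is hereditary if, for every admissible set $A$,
\[
|\omega(z)|\leq\Phi(|f(z)|)\ \text{ on }A\quad\Longrightarrow\quad|\alpha(z)|\leq\Phi(|z|)\ \text{ on }A.
\]
\end{definition}

Let $x\in\overline U$, and let $\theta$ be a branch of $\frac1{2\pi}\arg z$ near $x$. Then $\alpha-\theta$ takes integer values, and we set
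\[
\osc(x)=\lim_{\delta\to0}\operatorname{diam}\,(\alpha-\theta)\bigl(U\cap D(x,\delta)\bigr)\in\{0,1,2,\dots,\infty\}.
\]
We call $R>|f(0)|$ \emph{regular} if no critical value of $f$ has modulus $R$. This excludes only countably many $R$. Our goal is to prove the next two propositions.

\begin{prop}\label{caseB}
Suppose that $f$ satisfies {\rm(B)}. There is $R_1>0$ such that, for all large $\kappa$, the function $\Phi$ equal to $\kappa$ on $(0,R_1]$ and to $\infty$ elsewhere is hereditary. If moreover $|\omega|\leq\Phi(|f|)$ on $U$, then $\osc$ is bounded on $\overline U$.
\end{prop}

\begin{prop}\label{caseG}
Suppose that $f$ satisfies {\rm(G)} but not {\rm(B)}, and that
\begin{itemize}
\item[{\rm(P)}] for all large $R$ there is a path from $0$ to $\{|z|=R\}$ on which $|f|\leq2R$.
\end{itemize}
Let $\beta\in(p,2)$. If $R_0$ is regular and large enough, and $\kappa$ is large enough in terms of $R_0$, then
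\[
\Phi(t)=\kappa\max\Bigl\{1,\frac{\log t}{\log R_0}\Bigr\}^{\beta}
\]
is hereditary.
\end{prop}

\subsection{Barriers}

We work in the coordinate $\zeta=\log z$, and put $F(\zeta)=f(e^\zeta)$. For $A\subset U$ we write
\[
\widetilde A=\{\log|z|+2\pi i\alpha(z):z\in A\},
\]
and $\tilde a$ denotes the point of $\widetilde U$ over $a$. The set $\widetilde C=\exp^{-1}(C)$ is a simple $2\pi i$-periodic curve. We orient it upwards, which corresponds to the positive orientation of $C$. The increment of $\frac1{2\pi}\arg F$ along a path $\gamma$ is denoted by $\Delta(\gamma)$. Along one period of $\widetilde C$ it is at least $8$.

Fix an arc $\tau$ from $C$ to $a$ that avoids the zeros of $f$ and lies outside $C$, except for its initial point. Let $\tilde\tau$ be its lift ending at $\tilde a$, and let $c_0$ be the maximum of $|\Delta|$ over the initial subarcs of $\tilde\tau$.

A \emph{barrier} is a simple piecewise smooth curve $\eta:\R\to\C$ such that
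\begin{itemize}
\item $\eta$ tends to $\infty$ in both directions and avoids the zeros of $F$;
\item $\eta$ follows $\widetilde C$ upwards until some positive time, and afterwards stays strictly to the right of $\widetilde C$;
\item $\eta$ meets $\tilde\tau$ only at $\eta(0)$, which is the initial point of $\tilde\tau$.
\end{itemize}
The left side of a barrier contains a left half-plane, and its right side contains $\tilde a$.

\begin{lemma}\label{barrier}
Let $\eta$ be a barrier, and let $A$ be admissible with $|\omega|\leq\kappa$ on $A\cap\tau$. Suppose that
\begin{equation}\label{eq-barrier}
\Delta(\eta|_{[0,t]})>\omega(e^{\eta(t)})+\kappa+c_0\quad\text{whenever }\eta(t)\in\widetilde A.
\end{equation}
Then $\widetilde A$ does not meet $\eta$, and for every $z\in A$,
\begin{equation}\label{eq-height}
2\pi\alpha(z)\leq\sup\{\Im\zeta:\zeta\in\eta,\ \Re\zeta\leq\log|z|\}.
\end{equation}
\end{lemma}

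\begin{proof}
Suppose that some path in $\widetilde A$ joins $\tilde a$ to $\eta$. Let $\eta(t)$ be its first point on $\eta$. We have $t>0$, since $\widetilde U$ misses $\widetilde C$. Let $u$ be the last point of the path on $\tilde\tau$ before $\eta(t)$. The part of the path between these two points contains an arc $\gamma$ from $u$ to $\eta(t)$. Let $\tau'$ be the subarc of $\tilde\tau$ from $\eta(0)$ to $u$.

Then $\tau'\cup\gamma$ is a crosscut of the right side of $\eta$. It cuts off a bounded Jordan domain, whose positively oriented boundary consists of $\tau'$, of $\gamma$, and of $\eta|_{[0,t]}$ reversed. Since $F$ is entire, the argument principle gives
\[
\Delta(\eta|_{[0,t]})\leq\Delta(\tau')+\Delta(\gamma)\leq c_0+\omega(e^{\eta(t)})-\omega(e^u).
\]
This contradicts \eqref{eq-barrier}. Thus $\widetilde A$ lies on the right side of $\eta$. The horizontal half-line going left from a point of $\widetilde A$ must therefore meet $\eta$, and \eqref{eq-height} follows.
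\end{proof}

The lemma has a mirror image, obtained by applying it to $\overline{f(\bar z)}$, $-\alpha(\bar z)$ and $-\omega(\bar z)$. There the barrier follows $\widetilde C$ downwards, $\arg F$ must decrease enough along it, and the conclusion is a lower bound for $\alpha$.

Below, $c$ denotes constants that may depend on $f$ and on the fixed curves and parameters, but not on $\kappa$, on $A$, or on the radius $r$.

\subsection{Functions bounded on an unbounded connected set}

\begin{proof}[Proof of Proposition \ref{caseB}]
For some regular $R$ the set $\{|f|<R\}$ has an unbounded component. Let $\ell$ be a component of its boundary. By the maximum principle $\ell$ is not a closed curve. So it is a simple curve that tends to $\infty$ in both directions, and $\arg f$ is monotone along it.

Choose disjoint simple piecewise smooth curves $\sigma^+$ and $\sigma^-$ from $C$ to $\infty$, which avoid the zeros of $f$ and lie outside $C$ except for their initial points. We require them to coincide eventually with the ends of $\ell$ along which $\arg f$ increases and decreases, respectively. Let $R_1$ be an upper bound for $|f|$ on $\tau\cup\sigma^+\cup\sigma^-$. Fix lifts $\sigma_0^\pm$ of $\sigma^\pm$, and put $\sigma_N^\pm=\sigma_0^\pm+2\pi iN$.

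For large $N$, the curve $\eta$ that follows $\widetilde C$ up to the initial point of $\sigma_N^+$, and then follows $\sigma_N^+$, is a barrier. Along $\sigma_N^+$ we have $\Delta(\eta|_{[0,t]})\geq8N-c$. Let $A$ be admissible with $|\omega|\leq\Phi(|f|)$ on $A$. Then Lemma \ref{barrier} applies for every $N\geq\kappa/4+c$. The part of $\sigma^+$ in $\{|z|\leq R_1\}$ is compact, so \eqref{eq-height} gives
\[
\alpha(z)\leq\kappa/4+c\quad\text{for }z\in A,\ |z|\leq R_1.
\]
The mirror argument, with $\sigma^-_{-N}$, gives the same bound for $-\alpha$. Hence $\Phi$ is hereditary for large $\kappa$.

Now suppose that we may take $A=U$. For large $N$, the connected set $\widetilde U$ misses $\sigma_N^+$ and $\sigma_{-N}^-$, and so lies between them. The lifts of $\sigma^+$ cut the region to the right of $\widetilde C$ into strips $\Sigma+2\pi ij$, $j\in\Z$, and each lift of $\sigma^-$ stays in one of these strips. Therefore $\widetilde U$ is contained in
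\[
X=\bigcup_{|j|\leq N'}(\overline\Sigma+2\pi ij)
\]
for some $N'$. The intersection of $X$ with any closed left half-plane is compact. Also, two points of $X$ with the same exponential are at most $2\pi(2N'+1)$ apart. It follows that $\osc\leq2N'+1$.
\end{proof}

\subsection{Functions of moderate growth}

We now work under the hypotheses of Proposition \ref{caseG}. For regular $R$, let $\Omega_R$ be the component of $\{|f|<R\}$ that contains $0$. It is bounded, since (B) fails. Its boundary $C_R$ is an analytic Jordan curve, and $f:\Omega_R\to D(0,R)$ is proper, of some degree $\nu(R)$. Along each period of $\widetilde C_R=\exp^{-1}(C_R)$, the function $\frac1{2\pi}\arg F$ increases monotonically by $\nu(R)$.

Our barrier will gain argument by running along the curves $\widetilde C_R$. The first lemma shows that each turn gains a lot.

\begin{lemma}\label{degree}
For all large regular $R$ we have $\nu(R)\geq(\log R)^2/80$.
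\end{lemma}

\begin{proof}
Since $f$ is transcendental, there is $y\notin\Omega_R$ with $|y|\leq R^{1/8}$. By (P), there is a path from $0$ to $\{|z|=\sqrt R/2\}$ on which $|f|\leq\sqrt R$. This path lies in $\Omega_R$, and for each $s\in[R^{1/8},R^{3/8}]$ it contains a point $z$ with $|z-y|=s$.

By Koebe's theorem, the hyperbolic metric of $\Omega_R$, with curvature $-1$, has density at least $1/(2|z-y|)$. The Green function of $\Omega_R$ equals $\log\coth(\rho/2)$, where $\rho$ is the hyperbolic distance. Moreover, $\log(R/|f|)$ is the sum of the Green functions with poles at the zeros $w_1,\dots,w_{\nu(R)}$ of $f$ in $\Omega_R$. Hence
\[
\frac12\log R\leq\sum_{j=1}^{\nu(R)}\log\coth\Bigl(\frac14\Bigl|\log\frac{s}{|w_j-y|}\Bigr|\Bigr),\qquad R^{1/8}\leq s\leq R^{3/8}.
\]
We integrate with respect to $ds/s$. Since $\int_\R\log\coth(|x|/4)\,dx=\pi^2$, we obtain $(\log R)^2/8\leq\pi^2\nu(R)$.
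\end{proof}

The curves $C_R$ may reach very far from the origin, so we measure their winding in a conformal coordinate. Let $r\geq1$, and choose $r_*\in[2r,3r]$ such that $R_*=M(r_*)$ is regular. Then $r_*$ is the distance from $0$ to $C_{R_*}$. Let $\phi:\Omega_{R_*}\to\D$ be the conformal map onto the unit disc with $\phi(0)=0$ and $\phi'(0)>0$, and put $L=\log(16r_*)$. Two applications of Koebe's one-quarter theorem give $\phi(\D)\supset D(0,e^{-L})$.

Let $\psi$ be the conformal map of $\exp^{-1}(\Omega_{R_*})$ onto the left half-plane such that $e^{\psi(\zeta)}=\phi(e^\zeta)$ and $\Im(\psi(\zeta)-\zeta)\to0$ as $\Re\zeta\to-\infty$. It commutes with translation by $2\pi i$. Since $\phi$ is univalent in $D(0,2r)$, the compactness of the class of normalized univalent functions gives
\begin{equation}\label{eq-koebe}
|\Im\psi(\zeta)-\Im\zeta|\leq c\quad\text{for }\Re\zeta\leq\log r.
\end{equation}
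In the next two lemmas, $R$ is regular and $\max\{1,eM(1)\}\leq R<R_*$. In particular, $\D\subset\Omega_R$.

\begin{lemma}\label{radial}
Let $R'\in(R,R_*)$ be regular, with $\log R'\leq\nu(R)$. Then there is an arc from $\widetilde C_R$ to $\widetilde C_{R'}$, along which $\arg F$ is constant and $|F|$ is strictly increasing, whose image under $\psi$ has length at most $\sqrt L$.
\end{lemma}

\begin{proof}
We parametrize $C_R$ by $t=\arg f\in[0,2\pi\nu(R))$. For all but finitely many $t$, the segment $[Re^{it},R'e^{it}]$ contains no critical value of $f|_{\Omega_{R'}}$. It then has a lift from the corresponding point of $C_R$ to $C_{R'}$, and these lifts are pairwise disjoint. Their images under $\phi$ lie in $\{e^{-L}\leq|w|<1\}$, which has area $2\pi L$ in the metric $|dw|/|w|$. If $l(t)$ denotes their lengths in this metric, the Cauchy--Schwarz inequality yields
\[
\int_0^{2\pi\nu(R)}l(t)^2\,dt\leq2\pi L\log(R'/R)\leq2\pi L\,\nu(R).
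\]
So $l(t)\leq\sqrt L$ for some $t$.
\end{proof}

The following estimate is in the spirit of Ahlfors's spiral theorem.

\begin{lemma}\label{level}
Let $n$ be the least integer greater than $4L+\log_2(2L\log R_*)$. If a point moves upwards along $\widetilde C_R$ by at most $N$ periods, where $N$ is an integer, then $\Im\psi$ increases by at most $2\pi N+8n$.
\end{lemma}

\begin{proof}
Put $\Gamma=\psi(\widetilde C_R)$ and $G=F\circ\psi^{-1}$. Let $E$ be the part of the left half-plane to the right of $\Gamma$, and let $\zeta_0=x_0+iy_0$ be a leftmost point of $\Gamma$. To simplify the notation, we translate vertically so that $y_0=0$. By periodicity, it suffices to show that the arc of $\Gamma$ from $\zeta_0$ to $\zeta_0+2\pi i$ lies in $\{-2n<\Im\zeta<6n\}$.

The function $x\mapsto\max_{\Re\zeta=x}\log|G(\zeta)|$ is convex. It equals $\log R$ at $x_0$, and it is at most $\log M(1)\leq\log R-1$ for $x\leq-L$. Hence $x_0>-L$ and
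\begin{equation}\label{eq-slope}
\frac{\partial}{\partial x}\log|G|(\zeta_0)\geq\frac1L.
\end{equation}
In particular $\zeta_0+s\in E$ for small $s>0$. Let $Q$ be the component of $E\cap\{|\Im\zeta|<2n\}$ that contains these points. We claim that $Q$ meets $Q+2\pi ik$ for some integer $k\geq1$.

Suppose not. Then $Q$ has area at most $2\pi L$. Also, $\overline Q$ misses the imaginary axis, for otherwise $Q$ would contain a vertical segment of length $4n>2\pi$. Define $v=\log^+(|G|/R)$ on $Q$, and $v=0$ on the rest of the strip $\{|\Im\zeta|<2n\}$. Then $v$ is continuous and subharmonic in the strip, it has bounded support, and $v\leq\log R_*$. Let $\mu(y)$ be the supremum of $v$ on $\{|\Im\zeta|<y\}$.

For $y=1,3,\dots,2n-1$, the maximum principle shows that $v$ takes the value $\mu(y)$ at a point with $|\Im\zeta|=y$. The mean value inequality on the unit disc about this point gives
\[
\mu(y)\leq\frac1\pi\operatorname{area}\bigl(Q\cap\{y-1<|\Im\zeta|<y+1\}\bigr)\,\mu(y+1).
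\]
The area here exceeds $\pi/2$ for at most $4L$ values of $y$. Therefore
\[
\mu(1)\leq2^{4L-n}\log R_*<\frac1{2L}.
\]
On the other hand, $v$ vanishes on the line $\Re\zeta=x_0$. Comparison with the harmonic measure in a half-disc gives $v(\zeta_0+s)\leq\frac4\pi\mu(1)\arctan s$ for $0<s<1$. This contradicts \eqref{eq-slope}, and the claim is proved.

Since $2\pi k<4n$, we can join $\zeta_0$ to $\zeta_0+2\pi ik$ by an arc whose interior lies in $E\cap\{-2n<\Im\zeta<6n\}$. We add to it the horizontal half-lines going left from its endpoints. The result is a simple curve $\Lambda$ in the half-strip $\{\Re\zeta<0,\ -2n<\Im\zeta<6n\}$, and one side of $\Lambda$ is contained in this half-strip. The curve $\Gamma$ meets $\Lambda$ only at $\zeta_0$ and $\zeta_0+2\pi ik$, where it crosses $\Lambda$, and both ends of $\Gamma$ leave the half-strip. So the arc of $\Gamma$ between these two points lies in the half-strip.
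\end{proof}

\begin{proof}[Proof of Proposition \ref{caseG}]
Fix $q\in(1,2/\beta)$. Starting from $R_0$, choose regular numbers $R_s$ with
\[
\tfrac12(\log R_s)^q\leq\log R_{s+1}\leq(\log R_s)^q,\qquad s\geq0.
\]
If $R_0$ is large enough, then $(R_s)$ is increasing, $R_0\geq\max\{e,eM(1)\}$ and $C\cup\tau\subset\Omega_{R_0}$. By Lemma \ref{degree} we also have
\begin{equation}\label{eq-levels}
\log R_{s+1}\leq\nu(R_s)\qquad\text{and}\qquad\sum_{s\geq0}\frac{\Phi(R_{s+1})}{\nu(R_s)}\leq80\kappa\sum_{s\geq0}(\log R_s)^{\beta q-2}\leq\frac\kappa4.
\end{equation}
Fix a smooth arc $\sigma$ from $C$ to $C_{R_0}$ that avoids the zeros of $f$ and whose interior lies between these two curves. Let $\sigma_0$ be a lift of $\sigma$, and put $\sigma_N=\sigma_0+2\pi iN$. Fix $r_0\geq10$ with $\overline{\Omega_{R_0}}\subset D(0,r_0)$.

Let $r\geq r_0$, and let $R_*$, $\psi$, $L$ and $n$ be as above. Let $S\geq1$ be the first index with $R_S>M(r)$. We decrease $R_S$, if necessary, to a regular number in $(M(r),R_*)$. This preserves \eqref{eq-levels} for $s<S$. By (G),
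\begin{equation}\label{eq-sizes}
S\leq c\log\log r\qquad\text{and}\qquad L\leq n\leq c(\log r)^p.
\end{equation}
Put $N_s=\lceil\Phi(R_{s+1})/\nu(R_s)\rceil$. For a large integer $N$, we define a barrier $\eta$ as follows.
\begin{itemize}
\item It follows $\widetilde C$ up to the initial point of $\sigma_N$, and then follows $\sigma_N$.
\item For $s=0,\dots,S-1$, it runs upwards along $\widetilde C_{R_s}$ for at least $N_s$ and at most $N_s+1$ periods. It then crosses to $\widetilde C_{R_{s+1}}$ along a translate of the arc given by Lemma \ref{radial}.
\item Finally, it runs upwards along $\widetilde C_{R_S}$ forever.
\end{itemize}

Along $\sigma_N$ and $\widetilde C_{R_0}$ we have $|F|\leq R_0$ and $\Delta(\eta|_{[0,t]})\geq8N-c$. Along the arc leaving $\widetilde C_{R_s}$, and along $\widetilde C_{R_{s+1}}$, we have $|F|\leq R_{s+1}$ and
\[
\Delta(\eta|_{[0,t]})\geq8N-c+N_s\nu(R_s)\geq8N-c+\Phi(R_{s+1}).
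\]
Let $A$ be admissible with $|\omega|\leq\Phi(|f|)$ on $A$. The preceding inequalities show that Lemma \ref{barrier} applies for some $N\leq\kappa/4+c$.

Let $\zeta\in\eta$ with $\Re\zeta\leq\log r$. Since $R_S>M(r)$, the point $\zeta$ is not on the last piece of $\eta$. Up to the end of $\sigma_N$, the imaginary part along $\eta$ is at most $2\pi N+c$. Using \eqref{eq-koebe} at the end of $\sigma_N$ and at $\zeta$, and Lemmas \ref{radial} and \ref{level} in between, we get
\[
\Im\zeta\leq2\pi N+c+\sum_{s<S}\bigl(2\pi(N_s+1)+8n+\sqrt L\bigr).
\]
Together with \eqref{eq-height}, \eqref{eq-levels} and \eqref{eq-sizes}, this gives
\[
\alpha(z)\leq\frac\kappa2+c(\log r)^p\log\log r\leq\frac\kappa2+c(\log r)^\beta\quad\text{for }z\in A,\ |z|\leq r.
\]
The mirror argument gives the same bound for $-\alpha$. We take $r=\max\{|z|,r_0\}$. As $c$ does not depend on $\kappa$, the right-hand side is at most $\Phi(|z|)$ when $\kappa$ is large.
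\end{proof}

\section{A basin does not enclose another component}\label{separation}

In this section we combine the winding estimates with the dynamics, in order to prove the following theorem.

\begin{theorem}\label{path}
Let $U$ be an unbounded basin and $V\neq U$ a Fatou component, with $f^m(U)\subset U$ and $f^m(V)\subset V$. Suppose that one of the following holds:
\begin{enumerate}
\item $f$ satisfies {\rm(B)}, and $f^m$ is not injective on $V$;
\item $f$ satisfies {\rm(G)}, and $V$ is completely invariant for $f^m$.
\end{enumerate}
Then some point of $V$ can be joined to $\infty$ by a path in $\C\setminus\overline U$.
\end{theorem}

We first set up the backward induction. Fix $a\in U$. For $0\leq j<m$, let $U_j$ be the Fatou component that contains $a_j=f^j(a)$. Let $b_j\notin\overline{U_j}$, and let $\alpha_j$ be a branch of $\frac1{2\pi}\arg(z-b_j)$ on $U_j$. Indices are taken modulo $m$. Given $\Phi$, we call a set $A\subset U_j$ \emph{$j$-good} if $|\alpha_j(z)|\leq\Phi(|z-b_j|)$ on $A$.

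\begin{lemma}\label{descent}
With this notation, the following hold.
\begin{enumerate}
\item Each function $f_j(z)=f(z+b_j)-b_{j+1}$ satisfies {\rm(P)}.
\item There is $\kappa_0$ with the following property. Let $\Phi\geq\kappa_0$. Suppose that, for each $j$, a path connected set $A\subset U_j$ containing $a_j$ is $j$-good whenever $f(A)$ is $(j+1)$-good. Then $U$ is $0$-good.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a path $T_0\subset U$ from $a$ to $f^m(a)$. Given $z_0\in U$, let $T\subset U$ be a path from $a$ to $z_0$, and put
\[
A_{k,j}=\bigcup_{i\geq0,\ i\equiv j}f^i(T_0)\ \cup\bigcup_{i\geq k,\ i\equiv j}f^i(T).
\]
This is a path connected subset of $U_j$ containing $a_j$, and $f(A_{k,j})\subset A_{k+1,j+1}$. As $i\to\infty$ with $i\equiv j$, the sets $f^i(T_0\cup T)$ shrink to a point of $\overline{U_j}$. So their union over large $i$ is a connected set in a small disc that omits $b_j$. It follows that there are $\kappa_0$ and $\rho_0$, independent of $z_0$ and $T$, such that
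\[
|\alpha_j(z)|\leq\kappa_0\quad\text{and}\quad|z|<\rho_0\qquad\text{on }A_{k,j},
\]
for all $j$ and all large $k$.

Under the hypothesis of (2), downward induction on $k$ shows that every $A_{k,j}$ is $j$-good. Since $z_0\in A_{0,0}$, this proves (2).

For (1), let $R>\rho_0$ and choose $z_0$ with $|z_0|\geq R$. Let $k$ be the largest index for which some $A_{k,j}$ is not contained in $D(0,R)$. This set contains a path from $a_j$ to $\{|z|=R\}$, and $|f|<R$ on it. Adding a fixed initial segment to this path and translating, we obtain (P) for each of the functions $f_0,\dots,f_{m-1}$.
\end{proof}

The second lemma turns boundedness of the argument into continuity. In it we assume that $0\in V$, and $\osc$ refers to a branch $\alpha$ of $\frac1{2\pi}\arg z$ on $U$.

\begin{lemma}\label{tight}
Let $g$ be an iterate of $f^m$ with at least $d$ zeros in $V$. If $x\in\overline U$ and $\osc(x)>0$, then $\osc(g(x))\geq d$.
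\end{lemma}

\begin{proof}
Let $K\subset V$ be a continuum containing $0$ and $d$ zeros of $g$. Let $\theta$ and $\theta'$ be branches of $\frac1{2\pi}\arg z$ near $x$ and $g(x)$, and let $D$ be a small disc about $x$ that misses $K$. There are points $z,z'\in U\cap D$ at which $\alpha-\theta$ has different values. Join them by a simple polygonal arc $\gamma\subset U$ that meets the segment $[z,z']$ in finitely many points. Among these points there are two, $u$ and $u'$, that are consecutive along $\gamma$ and at which $\alpha-\theta$ has different values.

The subarc of $\gamma$ from $u$ to $u'$ and the segment $[u',u]$ form a Jordan curve with non-zero winding number about $0$. This curve misses $K$, so it surrounds $K$. By the argument principle,
\[
\bigl|(\alpha-\theta')(g(u'))-(\alpha-\theta')(g(u))\bigr|\geq d.
\]
We conclude by letting $D$ shrink to $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{path}]
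We first show that, after conjugation by a translation, $0\in V$ and $\osc$ vanishes on $\overline U$. If (B) holds, then hypothesis (2) implies hypothesis (1). So there are two cases.

\smallskip
\textbf{Case I:} hypothesis (1) holds.

The iterates of $f$ also satisfy (B), so we may assume that $m=1$. By Lemma \ref{many}, we may assume that $0\in V$ and that $f^k$ has at least $2^k$ zeros in $V$, for every $k$. As $V$ is simply connected, it contains a curve $C$ as in Section \ref{winding} for the function $f^3$. We take $\omega=\alpha\circ f^3$.

Proposition \ref{caseB} and Lemma \ref{descent}, both applied to $f^3$, give $|\alpha(z)|\leq\Phi(|z|)$ on $U$ when $\kappa$ is large. Hence $|\omega|\leq\Phi(|f^3|)$ on $U$, and $\osc$ is bounded by Proposition \ref{caseB}. Lemma \ref{tight}, with $g=f^k$ and $k$ large, now shows that $\osc\equiv0$.

\smallskip
\textbf{Case II:} hypothesis (2) holds and (B) fails.

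For $0\leq j<m$, let $V_j$ be the Fatou component that contains $f^j(V)$. Then $V_j\neq U_j$. Moreover $f^{-1}(V_{j+1})=V_j$. Indeed, a Fatou component that is mapped into $V_{j+1}$ contains a point $f^j(z)$, by Picard's theorem; then $f^m(z)\in V$, and so $z\in V$.

Choose points $b_j\in V_j$ that have infinitely many preimages under $f$ and under $f^m$. We may assume that $b_0=0$. Each $f_j$ satisfies (G) and (P) but not (B), and has infinitely many zeros in $V_j-b_j$. So Proposition \ref{caseG} applies to $f_j$, with a curve $C\subset V_j-b_j$, the domain $U_j-b_j$, the point $a_j-b_j$, and the branches $\alpha_j(z+b_j)$ and $\alpha_{j+1}(f(z+b_j))$. We can use the same $R_0$ and the same $\kappa\geq\kappa_0$ for all $j$.

By Lemma \ref{descent}, $\alpha_0$ is bounded on bounded subsets of $U$, so $\osc$ is finite everywhere. Since $f^m$ has infinitely many zeros in $V$, Lemma \ref{tight} with $g=f^m$ shows that $\osc\equiv0$.

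\smallskip
In both cases, the branch $\alpha$ of $\frac1{2\pi}\arg z$ extends continuously to $\overline U$. We finish with a version of the Borsuk--Eilenberg separation criterion. By Tietze's theorem and smoothing, there is a smooth function $h:\C\to\R$, constant near $0$, with $|h-\alpha|<1/4$ on $\overline U$. By Sard's theorem, the map
\[
\C\setminus\{0\}\to\R/\Z,\qquad z\mapsto\tfrac1{2\pi}\arg z-h(z),
\]
has a regular value in $(1/4,3/4)$. Its preimage is a one-dimensional submanifold that is closed in $\C\setminus\{0\}$ and misses $\overline U$. Near $0$ it is a single radial segment. The component containing this segment must therefore tend to $\infty$ at its other end, and it gives the required path.
\end{proof}

\section{Completely invariant components and applications}\label{applications}

\begin{proof}[Proof of the Main Theorems]
(1) Suppose that $U$ and $V$ are distinct Fatou components, both completely invariant for $f^m$. They are unbounded, and by Picard's theorem $f^m$ is injective on neither. By Theorem \ref{obstruction}, applied to $f^m$, neither contains a path tending to $\infty$. So $U$ is not a Siegel disc or a Baker domain, and is therefore a basin. Theorem \ref{path} gives a path from a point of $V$ to $\infty$ that misses $\overline U$. Since $\overline U\supset J(f)$, this path stays in $V$, which is a contradiction.

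(2) Suppose that $f^m$ is not injective on $V$. As above, Theorem \ref{path} gives a path in $V$ tending to $\infty$. This contradicts Theorem \ref{obstruction}, applied to $f^m$.
\end{proof}

The first application restores, for our two classes, a well-known consequence of Baker's assertion.

\begin{cor}
If $f$ satisfies {\rm(G)} or {\rm(B)}, then the number of Fatou components of $f$ is $0$, $1$ or $\infty$.
\end{cor}

\begin{proof}
By Picard's theorem, $f$ acts surjectively on the set of Fatou components. If this set is finite, then $f$ permutes it, and all components are completely invariant for some iterate of $f$. So there is at most one.
\end{proof}

The second application concerns Problem (2).

\begin{cor}
Let $U$ be a completely invariant Fatou component of $f$.
\begin{enumerate}
\item If $f$ satisfies {\rm(B)} and $U$ is a basin, then $f$ has no other basin.
\item If $f\in\BB$, then every periodic Fatou component other than $U$ is a Siegel disc.
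\end{enumerate}
\end{cor}

\begin{proof}
Let $V\neq U$ be a basin of period $m$. By the second Main Theorem, $f^m$ is injective on $V$, so $f^m(V)$ is simply connected. By a theorem of Herring \cite{Herring}, $V\setminus f^m(V)$ contains at most one point. Hence $f^m$ is an automorphism of $V$. The Koenigs or Fatou coordinate then maps $V$ conformally onto $\C$, which is impossible. This proves (1). A function in $\BB$ satisfies (B) and has no Baker domains \cite[Theorem 1]{EL}, so (2) follows from (1).
\end{proof}

In particular, a function in $\BB$ with two distinct attracting or parabolic cycles has no completely invariant Fatou component. Our method does not decide whether Siegel discs or wandering domains can coexist with such a component.

\end{document}
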